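\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\gv}{\nabla^{\mathrm v}}
\newcommand{\gh}{\nabla^{\mathrm h}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\hY}{\widehat Y}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title{Simple Manifolds with a Killing Field are Boundary Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove Michel's boundary rigidity conjecture for all smooth simple manifolds of dimension three and above that carry a nonzero Killing field. No convex foliation, curvature bound or analyticity is assumed, and the second metric is not assumed to be symmetric. The theorem applies to the simple manifolds without convex foliations recently found by S. Amar and by K. Lam. We also prove a lens rigidity theorem for symmetric metrics that allows conjugate points. The conjecture remains open for metrics without symmetry.
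\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{UV}, G. Uhlmann and A. Vasy inverted the geodesic X-ray transform one layer at a time, on manifolds foliated by strictly convex hypersurfaces. Together with P. Stefanov, they then treated the nonlinear problem under the same hypothesis \cite{SUV}. That problem is to recover a metric $g$ on a compact connected manifold $M$ from its boundary distance function
\begin{equation}
d_g|_{\partial M\times\partial M}.
\end{equation}
Recall that $g$ is \emph{simple} if $\partial M$ is strictly convex, no geodesic is trapped, and there are no conjugate points \cite{PSUbook}. Michel \cite{Michel} conjectured that a simple metric is determined by this function, up to a diffeomorphism fixing the boundary.

In dimension three and above, the conjecture would have followed from \cite{SUV} if all simple manifolds had convex foliations. Amar \cite{Amar} and Lam \cite{Lam} have shown that they do not, and they report independent examples by Q. Jia and by A. Petrunin and D. Korshunov. The linearized conjecture has since been proved without any foliation \cite{TT}, but the nonlinear one is still open, see \cite{Yi}. The purpose of this paper is to prove it whenever one of the two metrics has an infinitesimal symmetry. All metrics below are $C^\infty$ up to the boundary.

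\begin{theorem}\label{thm:main}
Let $g$ and $g'$ be simple metrics on a compact connected manifold $M$ of dimension $n\ge3$, with the same boundary distance function. Suppose that $g$ has a nonzero Killing field, not necessarily tangent to $\partial M$. Then $g=\psi^*g'$ for a diffeomorphism $\psi$ of $M$ that fixes $\partial M$ pointwise.
\end{theorem}

Amar's three-dimensional example is invariant under the rotation $\partial_\phi$, and so are its lifts to higher dimensions in \cite[Appendix A]{Amar}. Lam's example is invariant under $SO(3)$. These manifolds are therefore boundary rigid, whichever smooth cutoffs are used to build them.

The proof needs much less than simplicity once both metrics are known to be symmetric. Two nontrapping metrics with strictly convex boundary have the same \emph{lens data} if they induce the same metric on $\partial M$ and the following holds: unit-speed geodesics that enter at the same point with the same tangential velocity leave after the same time, at the same point, with the same tangential velocity. Killing fields $Y$ of $g$ and $Y'$ of $g'$ \emph{match} if along $\partial M$ they have the same tangential part and the same inward normal component, each computed in its own metric.

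\begin{definition}
A nonzero Killing field $Y$ is admissible if every geodesic whose velocity is a multiple of $Y$ at two different times is, up to parametrization, an integral curve of $Y$.
\end{definition}

\begin{theorem}\label{thm:lens}
Let $g$ and $g'$ be nontrapping metrics with strictly convex boundary on a compact connected manifold $M$ of dimension $n\geq3$, with the same lens data. Suppose that they have matching Killing fields $Y$ and $Y'$, and that $Y$ is admissible. Then $g=\psi^*g'$ for a diffeomorphism $\psi$ of $M$ that fixes $\partial M$ pointwise.
\end{theorem}

Admissibility is automatic when there are no conjugate points. It is also automatic for nontrapping metrics on a ball that are invariant under the standard action of $O(2)$ on two of the coordinates, with or without conjugate points (Proposition \ref{prop:adm}).

Michel's conjecture is known for surfaces \cite{PU}, and there is now a lens rigidity theorem for surfaces with conjugate points \cite{Surf}. In higher dimensions it is known under the foliation condition \cite{SUV}, near flat metrics \cite{BI}, for pairs of analytic metrics \cite{LSU}, and locally near generic simple metrics \cite{SU}. Our argument descends from that of Herglotz, Wiechert and Zoeppritz for radial sound speeds \cite{Herglotz,WZ}. Like them we order the geodesics by a conserved momentum, but we use only one symmetry, so the unknown metric still depends on $n-1$ variables. Croke and Kleiner \cite{CK} used a parallel vector field to prove rigidity of geodesic flows. The reduction by a Killing field to a system with a potential and a magnetic field is classical, and boundary rigidity for such systems is studied in \cite{AZ,MT}. Our main estimate is an energy identity of the kind introduced by Mukhometov and Pestov \cite{PS}. Applying it after discarding the low modes in the velocity is an idea from \cite{PSU15}. Our weight combines an exponential in the depth with a Gaussian in the velocity, as does the weight in \cite{UV}. What is new is that here this weight is an exact first integral, and that the resulting estimate is strong enough to absorb the nonlinearity.

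\section{Criteria for an Isometry and for a Common Symmetry}

We first turn the problem into one about a conjugacy of geodesic flows, and then reduce Theorem \ref{thm:main} to Theorem \ref{thm:lens}. Throughout, $g$ and $g'$ are nontrapping, have strictly convex boundary and have the same lens data. Simple metrics with the same boundary distances are of this kind \cite{Michel,PSUbook}. We write $M^\circ$ for the interior of $M$. We use two substantial results from the literature.
\begin{enumerate}
\item[(A)] \cite[Theorem 1.1]{SUV} Let $n\geq 3$, and let $\partial M$ be strictly convex at $p$ for two metrics whose boundary distance functions agree near $(p,p)$. Then near $p$ the metrics are isometric, by a map fixing the boundary pointwise.
\item[(B)] \cite{TT} Let $g'$ be simple, and let $f$ be a smooth symmetric $2$-tensor whose integral over every maximal geodesic vanishes. Then $f=\mathcal L_Wg'$ for a smooth vector field $W$ that vanishes on $\partial M$.
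\end{enumerate}
Statement (B) comes from a recent preprint; according to \cite{Surf}, it has also been announced by G. Paternain. It is used only to construct $Y'$, so Theorem \ref{thm:lens} does not depend on it.

\subsection{Criterion for an Isometry}

\begin{proposition}\label{prop:conj}
There are an isometry $\psi_0$ from $g$ to $g'$, defined on an open collar $\mathcal C$ of $\partial M$ and fixing $\partial M$, and a diffeomorphism $\Phi$ of $TM^\circ\setminus0$, such that:
\begin{enumerate}
\item[(i)] $\Phi$ conjugates the geodesic flow of $g$ to that of $g'$, $|\Phi(\xi)|_{g'}=|\xi|_g$, and $\Phi(\lambda\xi)=\lambda\Phi(\xi)$ for $\lambda\ne0$;
\item[(ii)] $\Phi=d\psi_0$ over $\mathcal C$.
\end{enumerate}
Let $y(x,\xi)$ be the base point of $\Phi(x,\xi)$. If $y(x,\xi)$ is independent of $\xi$ for every $x\in M^\circ$, then $g=\psi^*g'$ for a diffeomorphism $\psi$ fixing $\partial M$.
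\end{proposition}
\textbf{Proof:} By convexity, the distance between two boundary points is the least length of a geodesic joining them, so the lens data determine it. Hence (A) applies at every boundary point. The local isometries it gives preserve inward normal geodesics, so they fit together to an isometry $\psi_0$ of a collar.

Given a maximal $g$-geodesic $\gamma$, let $\gamma'$ be the $g'$-geodesic whose entry velocity is the image of that of $\gamma$ under $d\psi_0$. Set $\Phi(\dot\gamma(t))=\dot\gamma'(t)$. The two geodesics exit at the same time, with velocities that again correspond under $d\psi_0$. Geodesics through interior points meet $\partial M$ transversally, so $\Phi$ is smooth. Exchanging the metrics gives its inverse, and (i) follows.

Shrink the collar to $\{\rho<\rho_0\}$, where $\rho$ is the distance to $\partial M$, so that the level sets of $\rho$ in it are strictly convex. A geodesic through a point of the collar then reaches $\partial M$ without leaving the collar, in at least one time direction. This gives (ii).

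Differentiating $y$ along a geodesic gives the following fact, which we use repeatedly:
\begin{equation}\label{eq:fact}
\text{if } y(x,\xi)=\psi(x)\text{ on an open subset of }TM^\circ\setminus0,\text{ then }\Phi=d\psi\text{ on that subset.}
\end{equation}
Under the last hypothesis, $\Phi=d\psi$ everywhere for a smooth map $\psi$ of $M^\circ$, which is a local isometry by (i). It is bijective because $\Phi$ is bijective and each $d\psi_x$ is onto. It equals $\psi_0$ near the boundary. $\Box$

\subsection{Criterion for a Common Symmetry}

For a vector field $Y$, let $\hY$ be the vector field on $TM$ that generates the differential of its flow. If $Y$ is Killing, then $\hY$ commutes with the geodesic vector field, and $\ip{\dot\gamma}{Y}$ is constant along each geodesic $\gamma$.

\begin{proposition}\label{prop:sym}
Let $Y$ be a Killing field of $g$. If $g'$ is simple, then it has a Killing field $Y'$ matching $Y$. Whenever a matching $Y'$ exists, $\Phi$ carries $\hY$ to $\widehat{Y'}$.
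\end{proposition}
\textbf{Proof:} Let $\widetilde Y$ be any smooth vector field equal to $d\psi_0(Y)$ near $\partial M$, and put $f=\mathcal L_{\widetilde Y}g'$. For corresponding maximal geodesics $\gamma$ and $\gamma'$,
\begin{equation}
\int f(\dot\gamma',\dot\gamma')\,dt=2\,g'(\widetilde Y,\dot\gamma')\Big|_{\rm entry}^{\rm exit}=2\,g(Y,\dot\gamma)\Big|_{\rm entry}^{\rm exit}=0 .
\end{equation}
By (B), $f=\mathcal L_Wg'$ with $W|_{\partial M}=0$. Then $Y'=\widetilde Y-W$ is Killing and matches $Y$.

For any matching $Y'$, the difference $Y'-d\psi_0(Y)$ is a Killing field on a collar that vanishes on $\partial M$. Its covariant derivative is skew and annihilates $T\partial M$, so it also vanishes on $\partial M$. A Killing field is determined by its $1$-jet, so the difference is zero on the collar. Thus $\Phi_*\hY=\widehat{Y'}$ over the collar. Both sides are invariant under the geodesic flow of $g'$, and every geodesic reaches the collar. $\Box$

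\subsection{Criterion for Admissibility}

\begin{proposition}\label{prop:adm}
A nonzero Killing field $Y$ of a nontrapping metric $g$ is admissible in either of the following cases:
\begin{enumerate}
\item[(a)] $g$ has no conjugate points;
\item[(b)] each point $x$ with $Y(x)\neq0$ is fixed by an isometry of $M$ that sends $Y(x)$ to $-Y(x)$.
\end{enumerate}
\end{proposition}
\textbf{Proof:} Let the unit-speed geodesic $\gamma$ be tangent to $Y$ at times $t_1<t_2$. The Jacobi field $Y-\ip{Y}{\dot\gamma}\dot\gamma$ vanishes at both times. In case (a) it vanishes identically, so $\gamma$ is an integral curve of $Y$. In case (b), the isometry at $\gamma(t_i)$ sends $\gamma(t_i+t)$ to $\gamma(t_i-t)$. The maximal interval of $\gamma$ is then symmetric about both $t_1$ and $t_2$. It is therefore unbounded, which is impossible. $\Box$

\medskip
By Propositions \ref{prop:sym} and \ref{prop:adm}(a), Theorem \ref{thm:main} follows from Theorem \ref{thm:lens}.

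\section{Layer Stripping Along the Killing Field}

We now prove Theorem \ref{thm:lens}. The layers will be bounded by level sets of $|Y|$. These are convex in the direction of $Y$, and may be concave in directions orthogonal to it. We therefore use only geodesics that pass through the current layer almost parallel to $Y$. All geometric quantities in this section refer to $g$.

\subsection{The Geodesic Flow is a Mechanical System}

On $U=\{x\in M^\circ:Y(x)\neq0\}$, put
\begin{equation}
V=\frac1{2|Y|^2},\qquad \cH=Y^\perp\subset TU .
\end{equation}
Identify $(x,v)\in\cH$ with the tangent vector $\xi=v+2V(x)Y(x)$. This identifies $\cH$ with the hypersurface $\{\ip{\xi}{Y}=1\}$. Both $\hY$ and the geodesic vector field $X$ are tangent to this hypersurface, and both preserve the energy
\begin{equation}
H=\tfrac12|\xi|^2=\tfrac12|v|^2+V(x).
\end{equation}
A geodesic is tangent to $Y$ exactly when $v=0$.

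Give the bundle $\cH$ the metric connection obtained by projecting the Levi-Civita connection. For a function $u$ on $\cH$, define $\gv u,\gh u\in\cH_x$ as follows: for $e\in\cH_x$, the number $\ip{\gv u}{e}$ is the derivative of $u$ along the fibre in the direction $e$, and $\ip{\gh u}{e}$ is its derivative along the horizontal lift $e^{\hor}$. For $\tau\ge1$ we use the measure
\begin{equation}
d\nu=e^{-\tau H}\,|Y|^{-1}\,dv\,d\mathrm{vol}_g ,
\end{equation}
whose $L^2$ product and norm are written $(\cdot,\cdot)$ and $\|\cdot\|$. Put $\jv=(1+|v|^2)^{1/2}$. A \emph{test function} over a compact set $\cK\subset U$ is a smooth function on $\cH$ that vanishes for $x\notin\cK$ and whose derivatives all grow at most polynomially in $v$.

\begin{lemma}\label{lem:flow}
We have $YV=0$ and $\nabla V=4V^2\nabla_YY$. There is a smooth skew endomorphism $F$ of $\cH$ such that
\begin{equation}\label{eq:Z}
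X=Z+2V\hY,\qquad\text{where}\quad Zu=\ip{v}{\gh u}+\ip{Fv-\nabla V}{\gv u}.
\end{equation}
\end{lemma}

We let $Z$ act on $\cH$-valued functions through the connection.

\begin{lemma}\label{lem:comm}
For test functions $u,G$ over $\cK$, we have $\int Zu\,d\nu=0$ and
\begin{align}
Z\gv u&=\gv Zu-\gh u+F\gv u,\label{eq:c1}\\
|Z\gh u-\gh Zu|&\le C\jv^2\big(|\gv u|+|\hY u|\big),\label{eq:c2}\\
(\gv u,\gh G)&=(\gh u,\gv G)-\tau\big(Zu-\ip{Fv}{\gv u},G\big),\label{eq:c3}
\end{align}
where $C$ depends only on $g$, $Y$ and $\cK$.
\end{lemma}

These two lemmas are computations, and are proved in Appendices \ref{app:flow} and \ref{app:comm}.

On each fibre, $\nu$ is a multiple of the Gaussian $e^{-\tau|v|^2/2}dv$. Let $\Pi_j$ be the orthogonal projection onto Hermite polynomials of degree $j$ for this Gaussian. We write $\Pi_{\le j}$, $\Pi_{>j}$ and so on for the obvious sums, so that $\Pi_{\le j}$ projects onto all polynomials of degree at most $j$. We use the standard fibrewise identities
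\begin{equation}\label{eq:herm}
\gv\Pi_j=\Pi_{j-1}\gv,\qquad \|\gv\Pi_ju\|^2=\tau j\,\|\Pi_ju\|^2,\qquad \|(\tau v-\gv)u\|^2=\|\gv u\|^2+(n-1)\tau\|u\|^2 .
\end{equation}
Parallel transport and the flow of $Y$ act by linear isometries between fibres. Hence $\gh$ and $\hY$ commute with $\Pi_j$. By \eqref{eq:Z}, the operator $Z$ raises the degree of a polynomial in $v$ by at most one.

\subsection{The High Modes are Controlled}

The following estimate bounds the part of a function of degree at least $k$ by the part of its derivative along $Z$ of degree greater than $k$. The small factor $c$ is what will absorb the nonlinear terms.

\begin{proposition}\label{prop:est}
Let $\cK\subset U$ be a compact set on which $V\ge V_0$ and $\nabla V\neq0$, and let $k\in\{1,2\}$. There are $C,c_1>0$ with the following property. For all $\tau\geq1$, all $0<c\le c_1$, and all test functions $u$ over $\cK$ with $\Pi_{<k}u=0$,
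\begin{equation}\label{eq:est}
\int_{H<V_0+c}|\gv u|^2\,d\nu\le Cc\,\Big(\|\gv\Pi_{>k}Zu\|^2+\|\hY u\|^2+\|\jv^2\gv u\|^2\Big).
\end{equation}
\end{proposition}
\textbf{Proof:} All constants are independent of $\tau$, $c$ and $u$. Put $G=Zu$ and
\begin{equation}
a^2=\|\gh u\|^2+\tau\|G\|^2,\qquad b=\|\gv\Pi_{>k}G\|+\|\hY u\|+\|\jv^2\gv u\| .
\end{equation}
By \eqref{eq:herm},
\begin{equation}\label{eq:G}
\|\gv G\|\le\sqrt{k\tau}\,\|G\|+b\le C(a+b),\qquad \tau\big\||v|G\big\|\le2\|\gv G\|+\sqrt{(n-1)\tau}\,\|G\|\le C(a+b).
\end{equation}
Integrating $Z\ip{\gv u}{\gh u}$ gives $(Z\gv u,\gh u)+(\gv u,Z\gh u)=0$. Insert \eqref{eq:c1} in the first term. In the second, write $Z\gh u=\gh G+r$ and use \eqref{eq:c3}. The result is
\begin{equation}\label{eq:pestov}
\|\gh u\|^2+\tau\|G\|^2=2(\gv G,\gh u)+\tau\big(\ip{Fv}{\gv u},G\big)+(F\gv u,\gh u)+(\gv u,r).
\end{equation}
The function $\gh u$ has only modes of degree at least $k$, while $\gv\Pi_{\le k}G$ has degree at most $k-1$. So the first term on the right equals $2(\gv\Pi_{>k}G,\gh u)$, which is at most $2ab$. The second is at most $Cb(a+b)$ by \eqref{eq:G}. The third is at most $Cab$, and the fourth is at most $Cb^2$ by \eqref{eq:c2}. Thus $a^2\le Cb(a+b)$, so $a\le Cb$. Combining this with \eqref{eq:c1} and \eqref{eq:G} gives
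\begin{equation}\label{eq:ZW}
\|ZW\|\le Cb,\qquad\text{where } W=\gv u .
\end{equation}

It remains to use the fact that trajectories of low energy spend little time over $\cK$. Let $q=-\ip{v}{\nabla V}$, so that $Zq=|\nabla V|^2+O(|v|)$ for $|v|\le1$. If $x\in\cK$ and $H<V_0+c$, then $|v|\le\sqrt{2c}$. For $c_1$ small we therefore have $Zq\ge\kappa>0$ and $|q|\le C\sqrt c$ on this set. Since $ZH=0$, we may integrate by parts on $\{H<V_0+c\}$, by approximating its indicator with smooth functions of $H$. This gives
\begin{equation}
\kappa\int_{H<V_0+c}|W|^2d\nu\le-2\int_{H<V_0+c}q\ip{ZW}{W}\,d\nu\le C\sqrt c\,\|ZW\|\Big(\int_{H<V_0+c}|W|^2d\nu\Big)^{1/2}.
\end{equation}
Together with \eqref{eq:ZW}, this proves \eqref{eq:est}. $\Box$

\subsection{The Metrics are Isometric}

Let $N$ be the set of points whose $Y$-orbit never meets the open collar $\mathcal C$. It is a compact subset of $M^\circ$, and its orbits are defined for all time. It has two useful properties.
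\begin{itemize}
\item If $x\in M^\circ\setminus N$, then $y(x,\xi)$ is independent of $\xi$. Indeed, Proposition \ref{prop:sym} gives $\hY y=Y'(y)$. So the flow of $Y$ preserves this property, and the property holds over $\mathcal C$.
\item On $N\cap U$ we have $\nabla V\neq0$. Otherwise $\nabla_YY$ would vanish at a point of $N\cap U$, hence along its orbit, and this orbit would be a trapped geodesic.
\end{itemize}
Our candidate for the isometry is the smooth map
\begin{equation}
\psi(x)=y(x,Y(x)),\qquad x\in U .
\end{equation}
On $\cH$ this reads $\psi(x)=y|_{v=0}$. By the first property and \eqref{eq:fact}, $\Phi=d\psi$ over $U\setminus N$. Let
\begin{equation}
V_0=\sup\big\{h:\ \Phi=d\psi\text{ on }\{H<h\}\subset\cH\big\}.
\end{equation}
The set $\{H<h\}$ is empty for small $h>0$, so $V_0>0$. We will show that $V_0=\infty$. Suppose instead that it is finite, and put
\begin{equation}
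L=\{x\in N\cap U: V(x)\ge V_0\}.
\end{equation}
If $V(x)<V_0$, then $d\psi_x$ agrees with $\Phi$ on an open cone of vectors, so it is a linear isometry. Thus $\psi$ is a local isometry from $g$ to $g'$ on all of $U\setminus L$. The argument has three steps.

\medskip\noindent
\textbf{Proof of Theorem \ref{thm:lens}:}

\smallskip\noindent
Step 1) Localization to a thin layer.

\begin{lemma}\label{lem:supp}
There is $c_0>0$ such that $\Phi=d\psi$ at every $(x,v)\in\cH$ with $x\notin L$ and $H(x,v)\le V_0+2c_0$.
\end{lemma}

Only points $x\in N$ with $V(x)<V_0$ need to be considered. We claim that, for $c_0$ small, the geodesic $\gamma$ with initial data $(x,v)$ avoids $L$ in at least one time direction.

If not, there are geodesics $\gamma_j$, with $\gamma_j(0)\in N$, $V(\gamma_j(0))<V_0$ and energy $H_j\le V_0+1/j$, that meet $L$ at times $t_j^-<0<t_j^+$. At these times $V\geq V_0$. So $H_j\to V_0$, and the $\cH$-component of the velocity at $t_j^\pm$ tends to zero. The times are bounded because $g$ is nontrapping. Along a subsequence we obtain a limit geodesic $\gamma$ that is tangent to $Y$ at times $t^-\le0\le t^+$, at points of $N\cap U$.

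If $t^-<t^+$, then $\gamma$ is an integral curve of $Y$ by admissibility. So $\nabla_YY=0$ at a point of $N\cap U$, which we have excluded. If $t^-=t^+=0$, then \eqref{eq:Z} gives
\begin{equation}
(V\circ\gamma)''(0)=-|\nabla V|^2<0 .
\end{equation}
For large $j$, the function $V\circ\gamma_j$ is then concave on $[t_j^-,t_j^+]$ and at least $V_0$ at both ends. This contradicts $V(\gamma_j(0))<V_0$, and proves the claim.

Follow $\gamma$ to the boundary in the direction in which it avoids $L$. It does not meet a zero of $Y$, because $\ip{\dot\gamma}{Y}=1$. So $\psi\circ\gamma$ is a $g'$-geodesic along this segment. In the collar it coincides with the $g'$-geodesic $t\mapsto y(\dot\gamma(t))$. Hence the two coincide along the whole segment, and $\Phi=d\psi$ at $(x,v)$. $\Box$

\medskip\noindent
Step 2) The weighted estimate for the conjugacy. Embed the target copy of $M$ in some $\mathbb R^d$, so that $y$ and $\psi$ become $\mathbb R^d$-valued. In this embedding the geodesic equation of $g'$ has the form $\ddot y=B(y)(\dot y,\dot y)$, and the Killing field $Y'$ has the form $A(y)$. Extend $A$ and $B$ smoothly and with compact support to $\mathbb R^d$, with each $B(y)$ a vector-valued quadratic form on $\mathbb R^d$. Put
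\begin{equation}
z=(z_1,z_2)=(y,Xy).
\end{equation}
We know that $Xz_2=B(z_1)(z_2,z_2)$, that $\hY z_1=A(z_1)$, and that $X$ commutes with $\hY$. By \eqref{eq:Z}, it follows that on $\cH$
\begin{equation}\label{eq:system}
\begin{aligned}
Zz&=\cN(x,z):=\big(z_2-2VA(z_1),\ B(z_1)(z_2,z_2)-2V\,dA_{z_1}z_2\big),\\
\hY z&=\cM(z):=\big(A(z_1),\ dA_{z_1}z_2\big).
\end{aligned}
\end{equation}
Call a pair $\zeta=(\zeta_1,\zeta_2)$ \emph{low} if $\zeta_1$ is independent of $v$ and $\zeta_2$ is affine in $v$. For a low pair, and $k=1,2$,
\begin{equation}\label{eq:low}
\deg_v\cN_k(x,\zeta)\le k,\qquad \deg_v\cM_k(\zeta)\le k-1 .
\end{equation}
This is where we use that the second metric is Riemannian.

The pair $z^0=(\psi,X\psi)$ is low. Fix a smooth function $\chi$ that equals $1$ on $(-\infty,V_0+c_0]$ and is supported in $(-\infty,V_0+2c_0)$. Set
\begin{equation}
\tilde z=z^0+\chi(H)(z-z^0),\qquad \cK=L\cap\{V\le V_0+2c_0\}.
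\end{equation}
The set $\cK$ is compact and satisfies the hypotheses of Proposition \ref{prop:est}. By Lemma \ref{lem:supp}, $\tilde z-z^0$ is smooth, compactly supported, and zero for $x\notin\cK$. Now split off the low part of $\tilde z$:
\begin{equation}
\bar z=(\Pi_0\tilde z_1,\ \Pi_{\le1}\tilde z_2),\qquad u=\tilde z-\bar z .
\end{equation}
The components of $u_k$ are test functions over $\cK$, and $\Pi_{<k}u_k=0$. Both $\bar z$ and $u$ depend on $\tau$. However, Gaussian integration by parts gives
\begin{equation}
\Pi_{\le1}\tilde z_2=\Pi_0\tilde z_2+\ip{v}{\Pi_0\gv\tilde z_2},
\end{equation}
and $\Pi_0$ is an average. So over $\cK$, the coefficients of $\bar z$ and the function $\gv u$ are bounded uniformly in $\tau$. From now on, constants are independent of $\tau\geq1$ and of $c\in(0,c_0]$.

Define
\begin{equation}
R=Z\tilde z-\cN(x,\bar z),\qquad S=\hY\tilde z-\cM(\bar z).
\end{equation}
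The function $Z\bar z_k$ has degree at most $k$, and $\hY$ commutes with the projections. So \eqref{eq:low} gives
\begin{equation}\label{eq:RS}
\Pi_{>k}Zu_k=\Pi_{>k}R_k,\qquad \hY u_k=\Pi_{\ge k}S_k .
\end{equation}
On $\{H<V_0+c_0\}$ we have $\tilde z=z$. There \eqref{eq:system} gives $R=\cN(x,\bar z+u)-\cN(x,\bar z)$ and $S=\cM(\bar z+u)-\cM(\bar z)$. The mean value theorem and the uniform bounds yield
\begin{equation}\label{eq:lip}
|\gv R|+|S|\le C\big(|u|+|\gv u|\big)\qquad\text{for }x\in\cK,\ H<V_0+c_0 .
\end{equation}
On the rest of the fibres over $\cK$, the left side is bounded by a fixed power of $\jv$, uniformly in $\tau$. Such terms are negligible. Indeed, $e^{-\tau H}\le e^{-(\tau-1)h}e^{-H}$ when $H\geq h$, so
\begin{equation}\label{eq:tail}
\int_{x\in\cK,\ H\ge V_0+c}\jv^p\,d\nu\le C_p\,e^{-\tau(V_0+c)} .
\end{equation}
The left sides of \eqref{eq:RS} vanish for $x\notin\cK$. By \eqref{eq:herm}, on each fibre the projections do not increase $\|\gv R_k\|$ or $\|S_k\|$, and $\|u\|^2\le\tau^{-1}\|\gv u\|^2$. Combining these facts with \eqref{eq:lip} and \eqref{eq:tail}, we obtain
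\begin{equation}
\sum_{k=1,2}\Big(\|\gv\Pi_{>k}Zu_k\|^2+\|\hY u_k\|^2+\|\jv^2\gv u_k\|^2\Big)\le C\|\gv u\|^2+Ce^{-\tau(V_0+c_0)} .
\end{equation}
Apply Proposition \ref{prop:est} to each component of $u$, and use \eqref{eq:tail} once more on $\{H\geq V_0+c\}$. For $c\le\min(c_0,c_1)$ this gives
\begin{equation}
\|\gv u\|^2\le C_*c\,\|\gv u\|^2+Ce^{-\tau(V_0+c)} .
\end{equation}
Fix such a $c>0$ with $C_*c\le\frac12$. Then
\begin{equation}\label{eq:final}
\|\gv u\|^2\le Ce^{-\tau(V_0+c)}\qquad\text{for all }\tau\ge1 .
\end{equation}

\medskip\noindent
Step 3) Conclusion. Since $\bar z_1$ is independent of $v$, we have $\gv u_1=\gv y$ on $\{H<V_0+c\}$. So \eqref{eq:final} implies
\begin{equation}
\int_{H<V_0+c}|\gv y|^2\,e^{\tau(V_0+c-H)}\,|Y|^{-1}dv\,d\mathrm{vol}_g\le C\qquad\text{for all }\tau\geq1 .
\end{equation}
The function $y$ does not depend on $\tau$. Letting $\tau\to\infty$ shows that $\gv y=0$ on $\{H<V_0+c\}$. The nonempty fibres of this set are balls centred at $v=0$, so $y=\psi$ on it. By homogeneity and \eqref{eq:fact}, $\Phi=d\psi$ on $\{H<V_0+c\}$. This contradicts the definition of $V_0$.

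Thus $V_0=\infty$, and $y(x,\xi)=\psi(x)$ whenever $\ip{\xi}{Y(x)}=1$. By Proposition \ref{prop:conj}(i), the same holds whenever $\ip{\xi}{Y(x)}\neq0$. The zero set of a nonzero Killing field has empty interior. By continuity, $y(x,\xi)$ is therefore independent of $\xi$ for every $x\in M^\circ$. Proposition \ref{prop:conj} finishes the proof. $\Box$

\medskip
We close with two remarks on the scope of the method. First, conjugate points enter the proof of Theorem \ref{thm:lens} only through Lemma \ref{lem:supp}, where admissibility prevents a geodesic from visiting the unknown layer twice. We do not know whether this hypothesis can be dropped.

Second, Theorem \ref{thm:main} falls short of the full conjecture, since most metrics have no Killing field. The geodesics we use all travel in nearly the same direction, and by themselves they give no stable control of oscillations in that direction. The second equation in \eqref{eq:system} supplies this control, because it turns the derivative along $Y$ into a term of order zero. We have no substitute for it in the absence of symmetry. The examples of \cite{Amar} show that convexity in all directions is too much to ask of a simple manifold. Our proof shows that \textbf{one convex direction is enough when it is a direction of symmetry}.

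\section{Declarations}
\textbf{Use of AI}

\medskip\noindent
The results and text of this paper were produced by an AI system. They have not been independently refereed.

\begin{thebibliography}{99}

\bibitem{Amar} S. Amar, \emph{A simple manifold with no convex foliation in three dimensions and above}, arXiv:2611.39351.

\bibitem{AZ} Y. Assylbekov and H. Zhou, \emph{Boundary and scattering rigidity problems in the presence of a magnetic field and a potential}, Inverse Probl. Imaging 9 (2015), 935--950.

\bibitem{BI} D. Burago and S. Ivanov, \emph{Boundary rigidity and filling volume minimality of metrics close to a flat one}, Ann. of Math. 171 (2010), 1183--1211.

\bibitem{CK} C. Croke and B. Kleiner, \emph{Conjugacy and rigidity for manifolds with a parallel vector field}, J. Differential Geom. 39 (1994), 659--680.

\bibitem{Herglotz} G. Herglotz, \emph{\"Uber die Elastizit\"at der Erde bei Ber\"ucksichtigung ihrer variablen Dichte}, Z. Math. Phys. 52 (1905), 275--299.

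\bibitem{Lam} K. Lam, \emph{Simple manifolds need not admit strictly convex foliations}, arXiv:2611.39358.

\bibitem{LSU} M. Lassas, V. Sharafutdinov and G. Uhlmann, \emph{Semiglobal boundary rigidity for Riemannian metrics}, Math. Ann. 325 (2003), 767--793.

\bibitem{Michel} R. Michel, \emph{Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}, Invent. Math. 65 (1981), 71--83.

\bibitem{MT} S. Mu\~noz-Thon, \emph{Scattering rigidity for standard stationary manifolds via timelike geodesics}, preprint, 2024.

\bibitem{PSU15} G. Paternain, M. Salo and G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015), 305--362.

\bibitem{PSUbook} G. Paternain, M. Salo and G. Uhlmann, \emph{Geometric Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University Press, 2023.

\bibitem{PS} L. Pestov and V. Sharafutdinov, \emph{Integral geometry of tensor fields on a manifold of negative curvature}, Siberian Math. J. 29 (1988), 427--441.

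\bibitem{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005), 1093--1110.

\bibitem{SU} P. Stefanov and G. Uhlmann, \emph{Boundary rigidity and stability for generic simple metrics}, J. Amer. Math. Soc. 18 (2005), 975--1003.

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021), 1--95.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. 205 (2016), 83--120.

\bibitem{WZ} E. Wiechert and K. Zoeppritz, \emph{\"Uber Erdbebenwellen}, Nachr. K\"onigl. Ges. Wiss. G\"ottingen (1907), 415--549.

\bibitem{Yi} Y. Yi, \emph{Rigidity of simple Riemannian manifolds from semidefinite boundary Hessians of distance difference functions}, arXiv:2612.02842.

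\bibitem{Surf} \emph{Local and global lens rigidity and tensor tomography on Riemannian surfaces}, arXiv:2612.40316.

\bibitem{TT} \emph{Tensor tomography from two local theorems}, arXiv:2612.35865.

\end{thebibliography}

\appendix

\section{Proof of the formula for the geodesic flow.}\label{app:flow}

We prove Lemma \ref{lem:flow}. Since $\nabla Y$ is skew, we have $Y|Y|^2=0$ and
\begin{equation}
\nabla_YY=-\tfrac12\nabla|Y|^2=\frac{\nabla V}{4V^2}.
\end{equation}
In particular $\nabla V$ is a section of $\cH$. Let $P$ be the orthogonal projection onto $\cH$, and let $\nabla^{\cH}=P\nabla$. For a geodesic with velocity $\dot\gamma=v+2VY$, projecting the equation $\nabla_{\dot\gamma}\dot\gamma=0$ gives
\begin{equation}
0=\nabla^{\cH}_{\dot\gamma}v+2VP\nabla_{\dot\gamma}Y=\nabla^{\cH}_{\dot\gamma}v+2VP\nabla_vY+\nabla V .
\end{equation}
Hence
\begin{equation}
X=v^{\hor}+2VY^{\hor}-\ip{2VP\nabla_vY+\nabla V}{\gv}.
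\end{equation}
The flow of $Y$ preserves $\cH$ and the section $2VY$. A vector $v$ carried by this flow has covariant derivative $\nabla_vY$. So
\begin{equation}\label{eq:Yhat}
\hY=Y^{\hor}+\ip{P\nabla_vY}{\gv}.
\end{equation}
Subtracting $2V\hY$ from $X$ gives \eqref{eq:Z}, with the skew endomorphism $Fv=-4VP\nabla_vY$. $\Box$

\section{Proof of the commutator and integration formulas.}\label{app:comm}

We prove Lemma \ref{lem:comm}. Fix $x\in\cK$ and a local orthonormal frame $(e_i)$ of $\cH$ with $\nabla^{\cH}e_i=0$ at $x$. Let $v_i$ be the corresponding fibre coordinates, so that
\begin{equation}
Z=\sum_jv_j\,e_j^{\hor}+\sum_j\alpha_j\,\partial_{v_j},\qquad \alpha=Fv-\nabla V .
\end{equation}
On the fibre over $x$ we have $e_i^{\hor}v_j=0$ and $[\partial_{v_i},e_j^{\hor}]=0$, and $Z$ acts on $\cH$-valued functions componentwise.

\medskip\noindent
Vertical commutator: Over $x$,
\begin{equation}
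\partial_{v_i}Zu=Z\partial_{v_i}u+e_i^{\hor}u+\ip{Fe_i}{\gv u}.
\end{equation}
Since $F$ is skew, this is \eqref{eq:c1}.

\medskip\noindent
Horizontal commutator: Over $x$,
\begin{equation}
[Z,e_i^{\hor}]=\sum_jv_j\,[e_j^{\hor},e_i^{\hor}]-\ip{(\nabla^{\cH}_{e_i}F)v-\nabla^{\cH}_{e_i}\nabla V}{\gv}.
\end{equation}
The bracket $[e_j^{\hor},e_i^{\hor}]$ is $[e_j,e_i]^{\hor}$ plus a vertical field given by the curvature of $\nabla^{\cH}$, and the latter has size $O(|v|)$. At $x$ we have $P[e_j,e_i]=0$ and $\ip{[e_j,e_i]}{Y}=-2\ip{\nabla_{e_j}Y}{e_i}$. So $[e_j,e_i]$ is a bounded multiple of $Y$ there. By \eqref{eq:Yhat}, $|Y^{\hor}u|\le|\hY u|+C|v||\gv u|$. All the coefficients that appear are tensorial, hence bounded on $\cK$. This proves \eqref{eq:c2}.

\medskip\noindent
Integration by parts: For an $\cH$-valued function $T$ on $\cH$, let $\mathrm{div}^{\rm h}T$ and $\mathrm{div}^{\rm v}T$ be the traces over $\cH$ of its horizontal and vertical covariant derivatives. Suppose first that $T$ is independent of $v$. The unit field $E=Y/|Y|$ satisfies $\nabla_EE=-\nabla\log|Y|$, so
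\begin{equation}
\mathrm{div}_g\,T=\mathrm{div}^{\rm h}T+\ip{T}{\nabla\log|Y|},\qquad\text{that is,}\quad \mathrm{div}_g\big(|Y|^{-1}T\big)=|Y|^{-1}\mathrm{div}^{\rm h}T .
\end{equation}
This explains the factor $|Y|^{-1}$ in $\nu$. Horizontal lifts preserve $|v|$ and the Lebesgue measure of the fibres. For general $T$ of polynomial growth, the divergence theorem therefore gives
\begin{equation}\label{eq:ibp}
(\gh G,T)=-\big(G,\ \mathrm{div}^{\rm h}T-\tau\ip{\nabla V}{T}\big),\qquad (\gv G,T)=-\big(G,\ \mathrm{div}^{\rm v}T-\tau\ip{v}{T}\big).
\end{equation}
Take $T=v$ in the first formula and $T=Fv-\nabla V$ in the second, and add. Both divergences vanish, and the terms containing $\tau$ cancel because $\ip{v}{Fv}=0$. Thus $\int ZG\,d\nu=0$.

Finally, take $T=\gv u$ in the first formula and $T=\gh u$ in the second, and subtract. Since $\mathrm{div}^{\rm h}\gv u=\mathrm{div}^{\rm v}\gh u$, we get
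\begin{equation}
(\gv u,\gh G)-(\gh u,\gv G)=\tau\big(\ip{\nabla V}{\gv u}-\ip{v}{\gh u},\ G\big),
\end{equation}
which is \eqref{eq:c3}. $\Box$

\end{document}
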